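# Subword degenerations of symmetric orbit closures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamaker, Marberg and Pawlowski conjectured that involution pipe dreams describe Gröbner degenerations of Borel orbit closures in the space of symmetric matrices. We prove a statement of this shape for every symmetric space of a semisimple group, and for Kac–Moody symmetric spaces of the second kind. Each Borel orbit meets an explicit affine chart on which all orbit closures degenerate to unions of coordinate subspaces, and we find the isolated primary components of the initial ideals. This gives a local criterion for an orbit closure to be normal and Cohen–Macaulay, and extends Brion's theorem on multiplicity-free orbit closures to the Kac–Moody setting. It also gives a positive subword formula that contains both the AJS–Billey formula and the involution pipe dream formula.

## 1 Introduction

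Knutson and Miller [KM1, KM2] explained the pipe dream formula for Schubert polynomials by degenerating matrix Schubert varieties to subword complexes. Knutson [Kn] then showed that every Schubert variety, in any finite type, degenerates in this way near each of its torus-fixed points.

Involution pipe dreams were introduced in [HMP] as the combinatorial half of a similar theory for the orbits of $\mathrm O_n$ and $\mathrm{Sp}_n$ on flags. The Gröbner geometry was worked out for skew-symmetric matrices in [MP1], and is studied for symmetric matrices in [MP2, MMY]. These papers rely on minors and Pfaffians. Here we construct degenerations for all symmetric pairs at once, with no equations needed in advance.

### 1.1 Orbits and charts

Let $G$ be a connected reductive complex group or, more generally, a minimal symmetrizable Kac–Moody group with linearly independent simple roots and coroots. We use the standard notation $T,N,W,U^\pm,B^\pm$, and $\alpha_i,s_i,\varphi_i:\mathrm{SL}_2\to G$ for $i\in I$. Set
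$$e_i(r)=\varphi_i\begin{pmatrix}1&r\\0&1\end{pmatrix}\qquad\text{and}\qquad x_i(t)=\varphi_i\begin{pmatrix}t&-1\\1&0\end{pmatrix}.$$

Fix an involution $*$ of the Dynkin diagram, and an involutive anti-automorphism $\tau$ of $G$ that restricts to an algebraic automorphism of $T$ and has $\tau(\varphi_i(p))=\varphi_{i^*}(p^{\mathsf T})$. Fix also a central element $c$. We call $g\in G$ *symmetric* if $\tau(g)=cg$.

The group $G$ acts on the set $X$ of symmetric elements by $h\cdot g=hg\tau(h)$. Its orbits are symmetric spaces $G/K$, and every involution of a simply connected or adjoint semisimple group arises in this way. For infinite $W$ one obtains involutions of the second kind.

Each $g\in G$ lies in $U^-\nu(g)U^+$ for a unique $\nu(g)\in N$. Write $w(g)$ for the image of $\nu(g)$ in $W$. If $g$ is symmetric then so is $\nu(g)$, and we call the orbit $T\cdot\nu(g)$ the *label* of $g$. Let $X_\gamma$ be the set of elements with label $\gamma$. In finite type these sets are exactly the $B^-$-orbits in $X$ [Sp], so they correspond to the $K$-orbits on the flag variety.

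The *$i$-line* through $g\in X$ consists of the elements $x_i(t)\cdot g$ for $t\in\mathbb C$, together with $g$ at $t=\infty$. All but at most two values of $t$ give the same label, which we call *generic*. Let $\gamma$ be the label of $g$.

* If $\gamma$ is generic on this line, set $d_i(\gamma)=0$.
* Otherwise, let $d_i(\gamma)\in\{1,2\}$ count the values of $t$ with label $\gamma$, and let $\partial_i\gamma$ be the generic label.

These data depend only on $\gamma$, by Lemma 2.1. The relations $\partial_i\gamma\prec\gamma$ generate the *weak order* of [RS]. A label is *multiplicity-free* if no chain descending from it has a step with $d_i=2$.

For symmetric $n\in N$, the *slice* at $n$ is $\Sigma_n=X\cap U^+n\cap nU^-$. This is a smooth affine variety of finite dimension, as in [MS].

**Definition 1.1.** The *chart* of $n$ and a word $a_1\cdots a_l$ in $I$ is $A=\mathbb C^l\times\Sigma_n$, with the map
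$$\Phi(t_1,\dots,t_l,g)=x_{a_l}(t_l)\cdots x_{a_1}(t_1)\cdot g .$$
Let $Z_\gamma\subseteq A$ be the closure of $\Phi^{-1}(X_\gamma)$, and let $I_\gamma$ be its radical ideal.

When $l=0$, we call $Z_\gamma$ a *symmetric Kazhdan–Lusztig variety*. In finite type, $Z_\gamma$ has the singularities of $\overline{X_\gamma}$ up to smooth factors.

We call $n$ a *seed* if the following hold:

* $w(n)$ is the longest element $w_M$ of a finite standard parabolic subgroup, and $w_M\alpha_{i^*}=-\alpha_i$ for all $i\in M$.
* The set $J=\{j\in M:d_j(T\cdot n)>0\}$ consists of isolated nodes of $M$.

For a seed, $\Sigma_n=\{\prod_{j\in J}e_j(t_j)\,n\}$, and the label of such a point depends only on $E=\{j:t_j=0\}$. We denote this label by $\gamma_E$. A chart over a seed is thus an affine space with coordinates indexed by the disjoint union $J\sqcup[l]$. **Every label occurs on a chart over a seed.** These facts are proved in Section 2.3.

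### 1.2 Three theorems about subwords

Fix a chart over a seed.

**Definition 1.2.** Let $D\subseteq J\sqcup[l]$. Starting from $\delta=\gamma$, run through $k\in D\cap[l]$ in decreasing order, each time recording $m_k=d_{a_k}(\delta)$ and replacing $\delta$ by $\partial_{a_k}\delta$. We call $D$ a *subword for $\gamma$* if every $m_k$ is positive and the final label is $\gamma_{D\cap J}$. We put $m_j=1$ for $j\in D\cap J$, and write $\mathcal{SW}(\gamma)$ for the set of subwords for $\gamma$.

Initial ideals are taken in lexicographic order, with $t_l>\dots>t_1$ and the seed variables smallest.

**Theorem 1.3.** For every label $\gamma$, the isolated primary components of $\operatorname{init}(I_\gamma)$ are the ideals
$$\mathfrak q_D=(t_k^{m_k}:k\in D)\qquad\text{for }D\in\mathcal{SW}(\gamma).$$

This is the form of decomposition predicted for symmetric matrices in [HMP, §6.2].

**Example 1.4.** Let $G=\mathrm{GL}_3$, with $\tau$ the transpose and $c=1$, so that labels are involutions in $S_3$. Take the permutation matrix of $s_1$ as seed, with variable $u$, and the one-letter word $2$, with variable $t$. Then
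$$\Phi=\begin{pmatrix}u&t&1\\t&1&0\\1&0&0\end{pmatrix}.$$
The involutions $(1,2)$, $(2,3)$, $(1,3)$ have ideals $(u)$, $(t^2-u)$, $(t,u)$. The initial ideals are $(u)$, $(t^2)$, $(t,u)$.

Our second theorem concerns embedded components and singularities.

**Theorem 1.5.** Let $\gamma$ be a label.

(a) The ideal $\operatorname{init}(I_\gamma)$ is squarefree if and only if all $m_k=1$ for all $D\in\mathcal{SW}(\gamma)$. In this case $Z_\gamma$ is normal and Cohen–Macaulay.

(b) Suppose that for each $\delta\prec\gamma$, the variety $Z_\delta$ is normal on every chart. Then $\operatorname{init}(I_\gamma)=\bigcap_{D\in\mathcal{SW}(\gamma)}\mathfrak q_D$, and both $I_\gamma$ and $\operatorname{init}(I_\gamma)$ are Cohen–Macaulay.

**Corollary 1.6.**

(a) In finite type, suppose a chart over a seed meets $X_\delta$ and all its subwords for $\gamma$ have all $m_k=1$. Then $\overline{X_\gamma}$ is normal and Cohen–Macaulay along $X_\delta$.

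(b) In finite type, if $\overline{X_\delta}$ is normal for every $\delta\prec\gamma$, then $\overline{X_\gamma}$ is Cohen–Macaulay.

(c) In every Kac–Moody type, all symmetric Kazhdan–Lusztig varieties of a multiplicity-free label are normal and Cohen–Macaulay.

The finite type case of (c) is Brion's theorem [Br1, Br2], and (a) is a local refinement of it. Some hypothesis is necessary, since Pin found $\mathrm O_n$-orbit closures that are neither normal nor Cohen–Macaulay; see [KLR]. For $(\mathrm{GL}_{p+q},\mathrm{GL}_p\times\mathrm{GL}_q)$ all labels are multiplicity-free [Wy], so all our initial ideals are squarefree.

Let $S$ be the identity component of the stabilizer of $\Phi(0)$ in $T$. Define the following roots, regarded as characters of $S$:
$$\beta_k=s_{a_l}\cdots s_{a_{k+1}}\alpha_{a_k}\quad(k\in[l]),\qquad\beta_j=s_{a_l}\cdots s_{a_1}\alpha_j\quad(j\in J).$$
The torus $S$ acts on the chart with these weights. We call the chart *reduced* if $\ell(w(\Phi(0)))=\ell(w(n))+2l$.

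**Theorem 1.7.** In $H_S^*(A)$ we have
$$[Z_\gamma]=\sum_{D\in\mathcal{SW}(\gamma)}\ \prod_{k\in D}m_k\beta_k .$$
If the chart is reduced, then it is the slice at $\Phi(0)$ and every $\beta_k$ is a positive root. In finite type the sum is the restriction of the equivariant class of $\overline{X_\gamma}$ to $\Phi(0)$.

For $(G\times G)/G$ this is the formula of [AJS, Bi]. For $\mathrm{GL}_n/\mathrm O_n$ and $\mathrm{GL}_n/\mathrm{Sp}_n$ it applies at every orbit, and at the closed orbit it is the involution pipe dream formula. Section 5 explains this and gives a $K$-theoretic version.

**Remark.** Our induction on the word adapts Knutson's argument for Schubert varieties [Kn], which rests on the geometric vertex decompositions of [KMY]. The rank one analysis in Section 2 is standard in finite type [Sp, RS]. The additional ingredients are the charts, which allow Cayley transforms as letters, the local triviality statement in Lemma 3.1, and the treatment of steps of degree two.

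**Remark.** These results fall short of a complete analogue of Knutson and Miller's theory in three ways. They use chart coordinates, so they do not decide whether the minors considered in [HMP] generate prime ideals. They do not determine the embedded components in general. Finally, not every slice is a reduced chart over a seed. At the closed orbits of $\mathrm{Sp}_4/\mathrm{GL}_2$, for instance, Theorems 1.3 and 1.5 apply, but Theorem 1.7 does not give the class for the full stabilizer torus.

Section 2 describes lines, slices and seeds. Section 3 analyzes the effect of adding a letter to a chart. Section 4 proves Theorems 1.3 and 1.5 and Corollary 1.6. Section 5 treats the subword formulas, and Section 6 lists open problems.

## 2 Symmetric elements

### 2.1 The Birkhoff decomposition

We refer to [KP, Ku] for the standard facts in this subsection. All our families of elements of $G$ are finite products of morphisms from a variety to $T$ and the groups $\varphi_i(\mathrm{SL}_2)$. Such a family has these properties.

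* Each set $\{w\ge y\}$ is closed, and $\nu$ is a morphism on $\{w=y\}$.
* There is a regular function $\Delta_y$ that is nonzero where $w=y$ and zero where $w\not\le y$. One takes the matrix coefficient from the highest weight vector of a regular dominant weight $\lambda$ to the weight $y\lambda$.

The symmetric elements of $N$ over $y\in W$, if there are any, form a coset of the fixed group of an involution $\iota$ of $T$. The labels over $y$ are the cosets of $\{h\,\iota(h):h\in T\}$, which is the identity component of that group. Hence *the label is locally constant on any family where $w$ is constant*.

For $g\in X$, the element $y=w(g)$ is a twisted involution, meaning that $y^{-1}=y^*$. Twisted involutions carry a rank function $\hat\ell$ with the following property [RS, Hu]. If $y$ is the shortest and $y'$ the longest element of $\langle s_i\rangle y\langle s_{i^*}\rangle$, then $\hat\ell(y')=\hat\ell(y)+1$. We write $\hat\ell(\gamma)=\hat\ell(w(\gamma))$.

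### 2.2 Lines

For $p\in\mathrm{SL}_2$, the label of $\varphi_i(p)\cdot g$ depends only on the first row of $p$ up to scale. So the labels on the $i$-line through $g$ are a function on $\mathbb P^1$. Replacing $g$ by $\varphi_i(p)\cdot g$ only reparametrizes this function.

**Lemma 2.1.** Let $g\in X$, and let $y$ be the shortest element of $\langle s_i\rangle w(g)\langle s_{i^*}\rangle$. One of the following holds on the $i$-line through $g$.

(a) $s_iy\ne ys_{i^*}$, and $w=y$ except at one point, where $w=s_iys_{i^*}$.

(b) $s_iy=ys_{i^*}$, and $w=y$ except at two points, where $w=s_iy$.

(c) $s_iy=ys_{i^*}$, and $w=s_iy$ everywhere.

The generic label and the multiset of exceptional labels depend only on the label of $g$.

*Proof.* Let $L_i=T\varphi_i(\mathrm{SL}_2)$. Let $R^-$ and $R^+$ be the unipotent radicals of the parabolic subgroups $L_iU^-$ and $L_{i^*}U^+$. We can write $g\in R^-\bar gR^+$, where $\bar g=\varphi_i(q)\,m\,\varphi_{i^*}(q')$ and $m\in N$ lies over $y$. Then
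$$\nu(hgh')=\nu(h\bar gh')\qquad\text{for all }h\in L_i,\ h'\in L_{i^*}.\tag{2.1}$$

Suppose $s_iy\ne ys_{i^*}$. Then $m^{-1}e_i(r)m\in R^+$ and $m\,\tau(e_i(r))\,m^{-1}\in R^-$, so
$$\nu(\varphi_i(p)\cdot g)=\nu(\varphi_i(pq))\;m\;\nu(\varphi_{i^*}(q'p^{\mathsf T})).$$
Each outer factor leaves $T$ at exactly one point of $\mathbb P^1$. The two points coincide, because $y$ is a twisted involution while $s_iy$ and $ys_{i^*}$ are not. This is case (a). If $g$ is the exceptional point, we may take $\bar g=\nu(g)$. The generic label is then that of $x_i(0)\cdot\nu(g)$. Since $x_i(0)^2\in T$, each of the two labels determines the other.

Now suppose $s_iy=ys_{i^*}$. We can arrange that $m\varphi_{i^*}(p)m^{-1}=\varphi_i(p)$ for all $p$, and that $\bar g=\varphi_i(q)m$.

We claim that $\bar g\in L_im$ is determined by $g$. If $\bar gk$ is another choice, then (2.1) shows that $\nu(hk')=\nu(h)$ for all $h\in L_{i^*}$ and all conjugates $k'$ of $k$ in $L_{i^*}$. So all these conjugates lie in $U^+$, and $k=1$.

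It follows that $\bar g$ is symmetric, which forces $q^{\mathsf T}=\pm q$. Moreover $\varphi_i(p)\cdot\bar g=\varphi_i(pqp^{\mathsf T})m$. A symmetric $q$ has two isotropic lines, giving (b), and a skew-symmetric $q$ gives (c). In both cases $q$ is congruent to a monomial matrix by a lower unitriangular matrix. So the lines through $g$ and $\nu(g)$ carry the same labels. ∎

In particular, $\hat\ell(\partial_i\gamma)=\hat\ell(\gamma)-1$ whenever $d_i(\gamma)>0$.

### 2.3 Slices and seeds

Let $n\in N$ be symmetric, with $z=w(n)$. Then $U^+n\cap nU^-=U_zn$, where $U_z=U^+\cap nU^-n^{-1}$ is a unipotent group of dimension $\ell(z)$. The element $un$ is symmetric if and only if $u$ is fixed by the anti-involution $\iota(u)=n\tau(u)n^{-1}$ of $U_z$. As the fixed locus of an involution, $\Sigma_n$ is smooth. It is connected, since the logarithm identifies it with a vector space.

Write $x(t)=x_{a_l}(t_l)\cdots x_{a_1}(t_1)$. Any chart $A$ is the fixed locus of the involution $(t,u,t')\mapsto(t',\iota(u),t)$ of
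$$\hat A=\mathbb C^l\times U_z\times\mathbb C^l,$$
and $\Phi$ is the restriction of $\hat\Phi(t,u,t')=x(t)\,un\,\tau(x(t'))$. Put $n'=x(0)\cdot n$ and $z'=w(n')$. If $\ell(z')=\ell(z)+2l$, then $\hat\Phi$ is an isomorphism onto $U_{z'}n'$. Taking fixed points shows that *a reduced chart is the slice $\Sigma_{n'}$*.

The next lemma is essentially due to Springer [Sp].

**Lemma 2.2.** Let $M$ be the left descent set of a twisted involution $z$. If $z\alpha_{i^*}=-\alpha_i$ for all $i\in M$, then $z=w_M$. Consequently, every slice is a reduced chart over an element $n$ with $w(n)$ of this form.

*Proof.* The group $W_M$ is finite, and $z=w_Mv$ where $v$ has no left descents in $M$. The element $v^{-1}$ maps $\{\alpha_i:i\in M\}$ onto $\{\alpha_{i^*}:i\in M\}$. Suppose $k$ is a left descent of $v$. Then $v^{-1}\alpha_k$ is a negative root outside the span of the latter set. Modulo that span it agrees with $z^{-1}\alpha_k$, which is therefore negative. This gives $k\in M$, a contradiction. So $v=1$.

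If some left descent $i$ has $z\alpha_{i^*}\ne-\alpha_i$, then $\ell(s_izs_{i^*})=\ell(z)-2$. The last claim follows by induction on length. ∎

**Lemma 2.3.** If $n$ is a seed, then $\Sigma_n=\{\prod_{j\in J}e_j(t_j)\,n\}$, and two points have the same label if and only if the same coordinates vanish. Every label occurs on a chart over a seed with $J=\varnothing$.

*Proof.* For $i\in M$ we have $\iota(e_i(r))=e_i(\pm r)$. Since $e_i(r)\cdot n=e_i(r)\iota(e_i(r))\,n$, the sign is negative exactly in case (c) of Lemma 2.1, that is, when $i\notin J$.

The group $U_z$ is the direct product of the root subgroups for $j\in J$ and the group generated by the $e_i(r)$ for $i\in M\setminus J$. On the last factor $\iota$ is inversion, which fixes only the identity. This gives the description of $\Sigma_n$. A calculation in the commuting groups $\varphi_j(\mathrm{SL}_2)$ shows that $w=z\prod_{t_j\ne0}s_j$. Each level set of $w$ is connected, and so has a single label.

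Given any label $\gamma$, apply operators $\partial_i$ until a label $T\cdot n$ is reached with all $d_i=0$. Every left descent of $w(n)$ then falls under case (c). By Lemma 2.2, $n$ is a seed with $J=\varnothing$. The line through a point labeled $\partial_i\delta$ contains a point labeled $\delta$ at a finite value of $t$. So $\gamma$ occurs on the chart whose word lists the operators in reverse order. ∎

**Lemma 2.4.** In finite type, the map $B^-\times A\to X$ given by $(b,a)\mapsto b\cdot\Phi(a)$ is smooth.

*Proof.* For $g\in\Sigma_n$ we have $\mathfrak u_z+\operatorname{Ad}_g\mathfrak b^+\supseteq\mathfrak u^+$. So the product map $B^-\times U_zn\times B^+\to G$ is a submersion. It is equivariant for the involutions induced by $c^{-1}\tau$, and taking invariants in the tangent spaces proves the case $l=0$.

If the claim holds for $A$, then $L_iB^-\times A\to X$ is smooth by equivariance. The map $(b,t)\mapsto bx_i(t)$ is an open embedding of $B^-\times\mathbb C$ in $L_iB^-$. So the claim holds after adding the letter $i$. ∎

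## 3 Adding a letter

In this section $A'$ is any chart, not necessarily over a seed, with varieties $Z'_\gamma$. Adding the letter $i$ gives a chart $A=\mathbb C\times A'$ with new coordinate $t$. The labels extend to $\bar A=\mathbb P^1\times A'$, where $\{\infty\}\times A'$ carries the labels of $A'$. Let $\bar Z_\gamma$ be the closure of the set of points of $\bar A$ labeled $\gamma$.

### 3.1 Local triviality at infinity

**Lemma 3.1.** Each point $(\infty,a)$ has an analytic neighborhood isomorphic to $\mathbb D\times V$, where $\mathbb D$ is a disc and $V\subseteq A'$ is open, such that $\{0\}\times V$ is the fiber at infinity and the label of $(r,v)$ is the label of $v$.

*Proof.* Near infinity, the labels are those of $e_i(r)\cdot\Phi(a)$ with $r=-1/t$. Consider the larger family
$$g(r,r',a)=e_i(r)\,\hat\Phi(a)\,f(r')\qquad\text{on }\mathbb C^2\times\hat A',$$
where $f(r')=\tau(e_i(r'))$. Let $\sigma$ exchange $r$ and $r'$ and act on $\hat A'$ by its involution. Then $g\circ\sigma=c^{-1}\tau\circ g$, so $\sigma$ permutes the closed sets $\{w\ge y\}$. The fixed locus of $\sigma$ is our family $\mathbb C\times A'$.

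Each factor of $\hat\Phi$ runs through coset representatives for a Schubert cell. Moving $e_i(r)$ past the factors one at a time gives
$$e_i(r)\hat\Phi(a)=\hat\Phi(a')\,b\qquad\text{with }b\in B^+.$$
The element $b$ acts on $L_{i^*}B^+/B^+\cong\mathbb P^1$ and fixes the point $r'=0$. So $bf(r')\in f(r'')B^+$ for small $r'$, where $r''=0$ exactly when $r'=0$. Both $a'$ and $r''$ depend regularly on $(r,r',a)$.

The map $(r,r',a)\mapsto(r,r'',a')$ is the identity on $r=0$, so it is a local change of coordinates near $r=r'=0$. In the new coordinates, $w(g)=w(\hat\Phi(a')f(r''))$ does not depend on $r$. Let $\xi$ be the vector field $\partial/\partial r$ in these coordinates. It preserves the radical ideal of every set $\{w\ge y\}$. It also has $\xi(r)=1$, and $\xi(r')=0$ along $r'=0$.

The field $\xi+\sigma_*\xi$ preserves the same ideals. It is tangent to the fixed locus of $\sigma$, and within that locus it is transverse to $r=0$. Its flow gives the required product decomposition. Along the trajectories $w$ is constant, and hence so is the label. ∎

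In particular, the scheme-theoretic intersection of $\bar Z_\gamma$ with $\{\infty\}\times A'$ is the reduced scheme $Z'_\gamma$. If $Z'_\gamma$ is normal, then $\bar Z_\gamma$ is normal along this intersection.

Call a chart *pure* if there is an integer $e$ such that each nonempty $Z_\gamma$ has pure codimension $\hat\ell(\gamma)-e$. The slice at a seed is pure by Lemma 2.3.

**Lemma 3.2.** Assume $A'$ is pure, and let $d=d_i(\gamma)$.

(a) If $d=0$, then $\bar Z_\gamma=\mathbb P^1\times Z'_\gamma$.

(b) If $d>0$, then $\bar Z_\gamma$ projects onto $P=Z'_{\partial_i\gamma}$. Each component of $\bar Z_\gamma$ dominates a component of $P$. Over a general point of each component of $P$ there are exactly $d$ points, all with $t$ finite.

Consequently $A$ is pure.

*Proof.* In case (a), the label $\gamma$ fills a cofinite subset of every fiber that it meets. So $\bar Z_\gamma$ is a union of fibers, and Lemma 3.1 identifies its base as $Z'_\gamma$.

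In case (b), apply (a) to $\partial_i\gamma$. This shows that every fiber meeting the label $\gamma$ lies over $P$. Over a point labeled $\partial_i\gamma$, there are exactly $d$ points labeled $\gamma$, and none is at infinity. It remains to exclude components that do not dominate.

Put $y=w(\partial_i\gamma)$ and $y'=w(\gamma)$. These are the only twisted involutions in the Bruhat interval $[y,y']$. So $w\in\{y,y'\}$ on the open subset $P^\circ=\{w\le y'\}$ of $P$, and also on $\mathbb P^1\times P^\circ$. There, the set $\{w=y'\}$ is locally the zero set of the single function $\Delta_y$, and it contains no fiber. It therefore has pure dimension $\dim P$. The points labeled $\gamma$ form an open and closed subset of it.

By purity of $A'$, the part of $P^\circ$ where $w=y'$ has dimension less than $\dim P$. The fibers of $\{w=y'\}$ are finite, so no component lies over this part, and every component dominates a component of $P$. ∎

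### 3.2 Leading coefficients

Let $R=\mathbb C[A']$, so that $I_\gamma\subseteq R[t]$. Let $C_k\subseteq R$ be the ideal of coefficients of $t^k$ in elements of $I_\gamma$ of degree at most $k$. Then $C_0\subseteq C_1\subseteq\cdots$. We write $C_\infty$ for the union.

**Proposition 3.3.** Assume that $A'$ is pure, that $d=d_i(\gamma)>0$, and that $P=Z'_{\partial_i\gamma}$ is nonempty.

(a) We have $C_k=I(P)$ for $k<d$ and $\dim R/C_k<\dim P$ for $k\ge d$. Also $C_\infty=I(Z'_\gamma)$.

(b) If $P$ is normal, then $C_d=C_\infty$.

(c) If moreover $P$ and $Z'_\gamma$ are Cohen–Macaulay, then so is $Z_\gamma$.

(d) If moreover $d=1$ and $Z'_\gamma$ is normal, then $Z_\gamma$ is normal.

*Proof.* (a) By Lemma 3.2, over the generic point of each component of $P$, the ideal $I_\gamma$ is generated by a monic polynomial $F$ of degree $d$. This gives the first two claims. The closure $\bar Z_\gamma$ is defined by the homogenizations in $t$ of the elements of $I_\gamma$. So $C_\infty$ defines its fiber at infinity, which is $Z'_\gamma$ by Lemma 3.1.

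(b) The components of $P$ are disjoint. Let $\mathcal O$ be the local ring of a prime divisor of $P$, and choose $h\in\mathcal O$ so that $hF$ is primitive in $\mathcal O[t]$. The scheme $\bar Z_\gamma$ is reduced and all its components dominate. By Gauss's lemma, it is defined over $\mathcal O$ by the homogenization of $hF$. Hence $C_\infty\mathcal O=h\mathcal O$.

For $f\in C_\infty$, the coefficients of $fF$ are therefore regular in codimension one, and so regular on $P$. Lifting them to $R$ gives an element of $I_\gamma$ of degree at most $d$ whose coefficient of $t^d$ is $f$.

(c) Let $\mathcal Z$ be the closure of $\{(\epsilon,\epsilon t,a):\epsilon\ne0,\ (t,a)\in Z_\gamma\}$. It is flat over the $\epsilon$-line. By (a) and (b), its fiber at zero has ideal $C_0+t^dC_\infty$. There is an exact sequence
$$0\to(R/C_\infty)[t]\xrightarrow{\ t^d\ }R[t]/(C_0+t^dC_\infty)\to(R/C_0)[t]/(t^d)\to0.\tag{3.1}$$
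The outer terms are zero or Cohen–Macaulay of pure dimension $\dim P$, so the middle term is Cohen–Macaulay too.

The non-Cohen–Macaulay locus of $\mathcal Z$ is thus a closed set that misses $\epsilon=0$. It is stable under scaling $(\epsilon,t)$, and every orbit of this scaling has a limit with $\epsilon=0$. So the locus is empty.

(d) By (c) it suffices to show that $\bar Z_\gamma$ is regular in codimension one. Let $\Lambda\subseteq P$ be the set of points whose fiber in $\bar Z_\gamma$ is all of $\mathbb P^1$. Outside $\Lambda$, the map $\bar Z_\gamma\to P$ is finite and birational, and hence an isomorphism.

A divisor of singular points must therefore be a component of the nowhere dense set $\mathbb P^1\times\Lambda$. It would then meet the fiber at infinity. But $\bar Z_\gamma$ is normal there, by Lemma 3.1. ∎

If $P$ is empty, then so are $Z_\gamma$ and $Z'_\gamma$.

## 4 Initial ideals and singularities

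Fix a chart $A$ over a seed. For $l>0$, let $A'$ be the chart with the last letter $i=a_l$ removed, and mark its data with primes. Put $t=t_l$ and $d=d_i(\gamma)$. All these charts are pure by Lemma 3.2.

If $d=0$, then $\mathcal{SW}(\gamma)=\mathcal{SW}'(\gamma)$. If $d>0$, then
$$\mathcal{SW}(\gamma)=\mathcal{SW}'(\gamma)\ \sqcup\ \{D\sqcup\{l\}:D\in\mathcal{SW}'(\partial_i\gamma)\},\tag{4.1}$$
with $m_l=d$. Since $t$ is the largest variable,
$$\operatorname{init}(I_\gamma)=\bigoplus_{k\ge0}t^k\operatorname{init}(C_k).\tag{4.2}$$

*Proof of Theorem 1.3.* We use induction on $l$. For $l=0$, the ideal of $\gamma_E$ is $(t_j:j\in E)$ by Lemma 2.3. If $d=0$, the inductive step is Lemma 3.2(a). If $d>0$ and $Z'_{\partial_i\gamma}$ is empty, then there are no components and no subwords.

In the remaining case, (4.2) and Proposition 3.3(a) give
$$V(\operatorname{init}I_\gamma)=\big(\mathbb C\times V(\operatorname{init}I'_\gamma)\big)\ \cup\ \big(\{0\}\times V(\operatorname{init}I'_{\partial_i\gamma})\big).$$
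All subwords for $\gamma$ have the same size. By (4.1) and induction, the minimal primes are therefore the ideals $\mathfrak p_D=(t_k:k\in D)$ for $D\in\mathcal{SW}(\gamma)$. We compute the primary components by localizing.

If $l\notin D$, then $t$ is a unit at $\mathfrak p_D$. There (4.2) agrees with the ideal generated by $\operatorname{init}(C_\infty)=\operatorname{init}(I'_\gamma)$, whose component is $\mathfrak q_D$.

If $D=D'\sqcup\{l\}$, then for $k\ge d$ the ideal $\operatorname{init}(C_k)$ has codimension greater than $|D'|$. It becomes the unit ideal at $\mathfrak p_{D'}$. For $k<d$ it equals $\operatorname{init}(I'_{\partial_i\gamma})$. The component is thus $\mathfrak q_{D'}+(t^d)=\mathfrak q_D$. ∎

*Proof of Theorem 1.5.* In both parts we use induction on $l$. The cases where $l=0$, where $d=0$, or where $Z'_{\partial_i\gamma}$ is empty are immediate, so we exclude them.

(a) The condition is necessary by Theorem 1.3. If it holds, then (4.1) shows that $d=1$ and that the condition holds on $A'$ for both $\gamma$ and $\partial_i\gamma$. By induction, $Z'_\gamma$ and $Z'_{\partial_i\gamma}$ are normal and Cohen–Macaulay, with squarefree initial ideals. Proposition 3.3 shows that $Z_\gamma$ is normal and Cohen–Macaulay. With (4.2), it also shows that
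$$\operatorname{init}(I_\gamma)=\operatorname{init}(I'_{\partial_i\gamma})+t\operatorname{init}(I'_\gamma),$$
which is squarefree.

(b) The hypothesis passes from $\gamma$ to $\partial_i\gamma$, and it makes $Z'_{\partial_i\gamma}$ normal. Proposition 3.3(b) gives
$$\operatorname{init}(I_\gamma)=\operatorname{init}(I'_{\partial_i\gamma})+t^d\operatorname{init}(I'_\gamma).$$
Apply (3.1) with $C_0$ and $C_\infty$ replaced by their initial ideals. By induction, $\operatorname{init}(I_\gamma)$ is Cohen–Macaulay. It therefore has no embedded primes, and so equals $\bigcap_D\mathfrak q_D$. Finally, $Z_\gamma$ is Cohen–Macaulay by Proposition 3.3(c). ∎

*Proof of Corollary 1.6.* By Lemma 2.4, the scheme-theoretic preimage of $\overline{X_\gamma}$ in $B^-\times A$ is $B^-\times Z_\gamma$. Normality and the Cohen–Macaulay property pass in both directions along smooth maps, and every orbit meets a chart over a seed. So (a) and (b) follow from Theorem 1.5.

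In finite type, the same reasoning proves (c). It also shows that the codimension of $X_\gamma$ in its $G$-orbit differs from $\hat\ell(\gamma)$ by a constant. Hence every slice in finite type is pure.

Now let $G$ be arbitrary. By Lemma 2.2, any slice is a chart over some $n$ with $w(n)=w_M$ and $M^*=M$. The slice $\Sigma_n$ lies in the reductive $\tau$-stable Levi subgroup for $M$. A label of this subgroup that is multiplicity-free for $G$ is also multiplicity-free for the subgroup. So $\Sigma_n$ is pure, and its multiplicity-free varieties are normal and Cohen–Macaulay.

The multiplicity-free labels are closed under the operators $\partial_i$. By Lemma 3.2 and Proposition 3.3, both conclusions persist as letters are added. ∎

## 5 Subword formulas

### 5.1 Cohomology and K-theory

*Proof of Theorem 1.7.* For $h\in T$ we have $h\,x_i(t)=x_i(\alpha_i(h)t)\,s_i(h)$. Moving $h\in S$ through the factors of $\Phi$ shows that $\Phi$ is $S$-equivariant when $S$ acts on $A$ with the weights $\beta_k$. In particular each $Z_\gamma$ is $S$-stable.

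Passing to an initial ideal preserves the equivariant class. The class of a monomial ideal is the sum of the classes of its top-dimensional components, weighted by their lengths [KM1]. The component $\mathfrak q_D$ has length $\prod_{k\in D}m_k$, and its support has class $\prod_{k\in D}\beta_k$. This proves the formula.

A reduced chart is a slice by Section 2.3. Its $\beta_k$ are inversions of $w(\Phi(0))$, and so are positive. The last claim follows from Lemma 2.4, since $\Phi^*[\overline{X_\gamma}]=[Z_\gamma]$ and $A$ is equivariantly contractible. ∎

Call $D\subseteq J\sqcup[l]$ a *Hecke subword* for $\gamma$ if the procedure of Definition 1.2 can reach $\gamma_{D\cap J}$ when it is allowed, at each step, to keep $\delta$ instead of replacing it. We still require $d_{a_k}(\delta)>0$ for all $k\in D\cap[l]$. The twisted involutions along such a run are determined by $D$, starting from the seed. So there is at most one successful run.

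**Corollary 5.1.** If the conditions in Theorem 1.5(a) hold, then in $S$-equivariant $K$-theory
$$[\mathcal O_{Z_\gamma}]=\sum_D(-1)^{|D|-\operatorname{codim}Z_\gamma}\prod_{k\in D}(1-e^{-\beta_k}),$$
where the sum is over the Hecke subwords for $\gamma$.

*Proof.* When $d=1$, the sequence (3.1) gives
$$[\mathcal O_{Z_\gamma}]=[\mathcal O_{Z'_\gamma}]+(1-e^{-\beta_l})\big([\mathcal O_{Z'_{\partial_i\gamma}}]-[\mathcal O_{Z'_\gamma}]\big).$$
When $d=0$ the class is unchanged, and when $d=2$ the hypothesis makes all three varieties empty. Expanding this recurrence gives the sum, with one sign for each step that keeps its label. ∎

### 5.2 Involution pipe dreams

Suppose that every connected $M\subseteq I$ of finite type on which $*$ acts as $-w_M$ is a single node. By Lemma 2.2, every slice is then a reduced chart over a seed, so Theorem 1.7 applies at every label. This holds when $*$ is trivial and all connected subdiagrams of finite type have type A. In particular it holds in finite and affine type A.

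Let $G=\mathrm{GL}_n$, with $\tau$ the transpose and $c=1$. Labels are involutions $y\in S_n$. We have $d_i(y)=2$ if $y(i)=i+1$, and $d_i(y)=1$ at the other descents of $y$. The subwords for $y$ are those that spell involution words for $y$, with the letters of $J$ read first. If $\kappa(y)$ is the number of 2-cycles of $y$, then
$$\prod_{k\in D}m_k=2^{\kappa(y)-|D\cap J|}.$$

Give each cell $(j,i)$ with $i\le j$ and $i+j\le n$ the letter $i+j-1$. Use the main diagonal as $J$, and read the remaining diagonals in order. This is a reduced chart for the slice at $n\cdots321$. The root of the cell $(j,i)$ is $x_j-x_{n+1-i}$, which equals $x_i+x_j$ on $S$.

By [HMP, Thm. 1.2], the class of $\overline{X_y}$ is $2^{\kappa(y)}\hat{\mathfrak S}_y$. By [HMP, §3], the subwords for $y$ are its involution pipe dreams. Theorem 1.7 therefore reads
$$\hat{\mathfrak S}_y=\sum_{D\in\mathcal{ID}(y)}\ \prod_{(j,i)\in D}2^{-\delta_{ij}}(x_i+x_j).$$
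This is at first an identity on $S$. Replacing $y$ by $y\times1^n$ makes $x_1,\dots,x_n$ independent, so it is an identity of polynomials.

For $c=-1$ and $n$ even, take the seed over $s_1s_3\cdots s_{n-1}$. It has $J=\varnothing$, and the same word gives the fixed-point-free formula. Thus both pipe dream formulas of [HMP] are the multidegrees of Gröbner degenerations.

## 6 Future directions

The slices missed by Theorem 1.7 come from symmetric pairs of equal rank. For $\mathrm{GL}_p\times\mathrm{GL}_q$, their singularities are studied in [WWY].

**Problem 6.1.** Find a type-uniform formula for the class of an orbit closure at a closed orbit of an equal rank pair, as a positive sum of products of noncompact roots.

By Proposition 3.3, embedded components can appear only after the recursion meets a non-normal variety.

**Problem 6.2.** Describe the ideals $C_k$ for $k\ge d$ when $P$ is not normal, and hence the full ideal $\operatorname{init}(I_\gamma)$ for every label.

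Our charts start from an open orbit or a seed. Kac–Moody involutions of the first kind need not have open orbits.

**Problem 6.3.** Extend Theorems 1.3 and 1.5 to involutions of the first kind.
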